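\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RH}{\mathbb{H}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\bfK}{\mathbf{K}}
\newcommand{\bfL}{\mathbf{L}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dbar}{\bar{\partial}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{eg*}{Example}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
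\numberwithin{equation}{section}

\begin{document}

\title[Coulomb gases near a rough hard wall]{Edge behavior of two-dimensional Coulomb gases near a rough hard wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the determinantal Coulomb gas in the plane when a hard wall along an arbitrary Jordan curve runs through the droplet. No symmetry of the potential and no regularity of the wall are assumed. Near almost every point of the wall, with respect to harmonic measure, all but a vanishing fraction of the particles can be matched exactly with those of a gas without potential. When the wall is a quasicircle, we find all scaling limits at every point where the wall charge has finite density with respect to harmonic measure. They are described by a Faber-type operator, and the Laplace-type kernel of truncated unitary matrices is the case of a flat tangent.
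\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the microscopic structure of a planar Coulomb gas that is pressed against an impenetrable wall. We place $N$ particles in an open set $\calD\subset\C$ according to the law
\begin{equation}\label{Gibbs}
\frac1{Z_N}\prod_{j<k}|z_j-z_k|^2\prod_{j=1}^N e^{-NQ(z_j)+h(z_j)}\,d\mu(z_j),\qquad d\mu=w\,\1_{\calD}\,dA .
\end{equation}
Here $Q$ is the external potential and $h$ is a bounded perturbation. The main examples of the weight are $w=1$ and $w=\dist(\cdot,\partial\calD)^\alpha$. The exponent $2$ makes the system determinantal.

Without a wall, the particles fill a compact set $S$, the droplet. Their statistics on the scale $N^{-1/2}$ are universal in the bulk of $S$ \cite{AHM} and at its regular boundary points \cite{HW,CW}.

If the wall $\Gamma=\partial\calD$ lies in the interior of $S$, a positive fraction of the particles is pushed into a much thinner layer along $\Gamma$. Seo \cite{Seo} analyzed this layer for a radially symmetric potential, a concentric disk $\calD$, and $w=\dist(\cdot,\Gamma)^\alpha$ with $\alpha>-1$. On the scale $N^{-1}$ it converges to the determinantal process with kernel
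\begin{equation}\label{Kalpha}
K^{(\alpha)}(\zeta,\eta)=\frac{(2\re\zeta)^{\alpha/2}(2\re\eta)^{\alpha/2}}{\Gamma(\alpha+1)}\int_0^1x^{\alpha+1}e^{-x(\zeta+\bar\eta)}\,dx,\qquad \re\zeta,\ \re\eta>0,
\end{equation}
which is known from truncated unitary matrices \cite{ZS}. Cronvall and Wennman \cite{CW} removed the symmetry assumption when $\alpha=0$ and both the potential and the wall are real-analytic.

We remove all regularity assumptions on the wall. A Jordan curve may have no tangents, and its harmonic measure may be singular with respect to length, so neither the scale $N^{-1}$ nor the kernel \eqref{Kalpha} can be expected to persist. We show that the layer is nevertheless universal: it depends on the potential only through one number at each point, the density of the wall charge with respect to harmonic measure.

Theorem \ref{thm:1} holds for every Jordan curve and for general weights $w$. It compares \eqref{Gibbs} with a gas that has the same wall and no potential. The two gases can be coupled so that the number of particles that do not coincide is, to leading order, the minimum forced by their equilibrium measures.

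Theorem \ref{thm:2} is a pointwise result for quasicircles and $w=1$. This class includes the Koch snowflake and many Julia sets. The theorem identifies the microscopic scale and all limits of the correlation functions. It gives $K^{(0)}$ at every point of a $C^1$ wall, and new limit processes at fractal walls.

Section \ref{sec:main} describes the model and states the results. Section \ref{sec:comp} proves the comparison theorem, and Section \ref{sec:lim} computes the scaling limits.

\subsection*{Notation}
We write $\RH=\{\re\xi>0\}$, and $D(p,r)$ is an open disk. We put $\Delta=\partial\dbar$ and $dA=dx\,dy/\pi$. The space of holomorphic functions in $L^2(U,dA)$ is $A^2(U)$. For operators, $\|\cdot\|_1$ is the trace norm and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. For a signed measure $\nu$, $|\nu|$ is its variation and $\|\nu\|=|\nu|(\C)$.

\section{Coulomb gas ensembles with a rough hard wall}\label{sec:main}

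\subsection{Equilibrium measures and droplets}
Let $Q:\C\to\R$ be continuous, with $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$. Let $\sigma_0$ be the probability measure that minimizes
\[
\iint\log\frac1{|z-\zeta|}\,d\nu(z)\,d\nu(\zeta)+\int Q\,d\nu ,
\]
and let $S$ be its support. For a suitable constant, the function $V_0(z)=\mathrm{const}+\int\log|z-a|^2d\sigma_0(a)$ satisfies $V_0\le Q$ on $\C$ and $V_0=Q$ on $S$; see \cite[Chapter I]{ST}.

Throughout the paper we make the following assumption.
\begin{quote}
\emph{$\Gamma$ is a Jordan curve in the interior of $S$, and in a neighborhood of $\Gamma$ the potential $Q$ is of class $C^2$ with $\Delta Q>0$.}
\end{quote}
Then $V_0=Q$ and $d\sigma_0=\Delta Q\,dA$ near $\Gamma$.

\subsection{Localization}
Let $\Omega$ be either component of $\hat\C\setminus\Gamma$. The particles are excluded from $\overline\Omega$, so that $\calD=\C\setminus\overline\Omega$. Thus we treat both confinement and holes. We assume that $h:\C\to\R$ is bounded and continuous. The weight $w:\calD\to(0,\infty)$ is continuous, integrable on bounded subsets of $\calD$, and bounded near infinity.

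If $\infty\in\Omega$, put $o=\infty$ and $m(z)=z$. Otherwise fix $o\in\Omega$ and put $m(z)=1/(z-o)$. In both cases $m$ is bounded on $\calD$. Let $\Psi$ map $\{|u|>1\}\cup\{\infty\}$ conformally onto $\Omega$ with $\Psi(\infty)=o$. By Carath\'eodory's theorem, $\Psi$ and its inverse $\Phi$ extend to homeomorphisms of the closures. Let $\omega$ be the harmonic measure of $\Omega$ at $o$. The Green function $G$ of $\Omega$ is given by
\begin{equation}\label{Green}
2G(z,a)=\log\Big(1+\frac{(|u|^2-1)(|v|^2-1)}{|u-v|^2}\Big),\qquad u=\Phi(z),\quad v=\Phi(a).
\end{equation}
Put $g=G(\cdot,o)=\log|\Phi|$. We extend $g$ and $G(\cdot,a)$ by zero outside $\Omega$.

The balayage of $\sigma_0|_\Omega$ to $\Gamma$ is $\rho\,\omega$, where
\begin{equation}\label{rho}
\rho(p)=\int_\Omega\frac{|\Phi(a)|^2-1}{|\Phi(a)-\Phi(p)|^2}\,d\sigma_0(a)\in(0,\infty],\qquad p\in\Gamma .
\end{equation}
Since $\int\rho\,d\omega=\sigma_0(\Omega)$, the density $\rho$ is finite $\omega$-almost everywhere. Set
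\begin{equation}\label{sigmaV}
\sigma=\sigma_0|_{\overline\calD}+\rho\,\omega,\qquad V=V_0+2\int_\Omega G(\cdot,a)\,d\sigma_0(a).
\end{equation}
By the basic property of balayage \cite[Sections II.4--5]{ST}, $V(z)=\mathrm{const}+\int\log|z-a|^2d\sigma(a)$. Moreover, $V\le Q$ on $\overline\calD$, with equality on the support of $\sigma$. Hence $\sigma$ is the equilibrium measure of $Q$ on $\overline\calD$, and $V$ is continuous by the continuity principle. This description of $\sigma$ is standard; see \cite{Ch,CW}.

\subsection{Universality at a Jordan wall}
Let $\calX_N$ be the configuration \eqref{Gibbs}. It is the determinantal process of the orthogonal projection $\Pi_N$ of $L^2(\mu)$ onto
\[
\calW_N=\{Pe^{-NQ/2+h/2}:\deg P<N\}.
\]
The \emph{wall gas} $\calY_M$ is the determinantal process of the projection $\Lambda_M$ of $L^2(\mu)$ onto
\[
\calP_M=\{(P\circ m)\,m':\deg P<M\}.
\]
It does not depend on $Q$ or $h$. For bounded $\calD$ it is the system \eqref{Gibbs} with $M$ particles and $Q=h=0$. We write $\bfK_N$ and $\bfL_M$ for the kernels of the two projections, and put $\bfR_N(z)=\bfK_N(z,z)$ and $\bfL_M(z)=\bfL_M(z,z)$. For a real Borel function $\theta$, the projection $\Lambda_M^\theta=e^{i\theta}\Lambda_Me^{-i\theta}$ defines the same process as $\Lambda_M$.

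\begin{thm}\label{thm:1}
Let $\Gamma$ be any Jordan curve as above. Fix $t>0$, and let $M=\lfloor tN\rfloor$.
\begin{enumerate}
\item[(a)] There are real Borel functions $\theta_N$ such that
\[
\lim_{N\to\infty}\frac1N\big\|\Pi_N-\Lambda_M^{\theta_N}\big\|_1=\|\sigma-t\omega\| .
\]
\item[(b)] The gases $\calX_N$ and $\calY_M$ can be coupled so that their symmetric difference satisfies
\[
\lim_{N\to\infty}\frac1N\,\E\sum_{z\in\calX_N\triangle\calY_M}\varphi(z)=\int\varphi\,d|\sigma-t\omega|
\]
for every bounded continuous function $\varphi$.
\end{enumerate}
No other choice of $\theta_N$ gives a smaller lower limit in \textup{(a)}. The same holds for the coupling in \textup{(b)} when $\varphi\ge0$.
\end{thm}

Harmonic measure is singular with respect to area \cite{Ma}, even if $\Gamma$ has positive area. Therefore
\[
|\sigma-t\omega|=\sigma_0|_{\overline\calD}+|\rho-t|\,\omega .
\]
By differentiation of measures, for $\omega$-almost every $p$ and $t=\rho(p)$,
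\[
|\sigma-t\omega|(D(p,r))=o\big(\sigma(D(p,r))\big),\qquad r\to0 .
\]
So, letting first $N\to\infty$ and then $r\to0$, all but a vanishing fraction of the particles in $D(p,r)$ have exactly the same positions in $\calX_N$ and in $\calY_{\lfloor\rho(p)N\rfloor}$. This form of universality needs no choice of a microscopic scale.

\begin{rmk*}
Let $Q$ and $h$ be radial, $\calD=D(0,R)$, and $w=(R-|z|)^\alpha$ with $\alpha>-1$. Then $\rho$ is constant. For $t=\rho$, the expected number of mismatches within distance $O(1/N)$ of $\Gamma$ is $o(N)$. After averaging the coupling over rotations, any given window of diameter $O(1/N)$ at the wall contains a mismatch with probability $o(1)$. Since
\[
\int|z|^{2j}d\mu\sim2\,\Gamma(\alpha+1)R^{2j+2+\alpha}(2j)^{-\alpha-1},
\]
the kernel of $\calY_M$ on the scale $R/M$ is asymptotically a Riemann sum for \eqref{Kalpha}. We thus recover the limit process of \cite{Seo} for all $\alpha>-1$.
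\end{rmk*}

\subsection{Scaling limits at a quasicircle}
Now let $w=1$ and let $\Gamma$ be a quasicircle, so that $\Psi$ extends to a quasiconformal homeomorphism of the sphere. Fix $p\in\Gamma$, and precompose $\Psi$ with a rotation so that $\Psi(1)=p$. For large real $M$ define
\[
r_M=\Psi(e^{1/M})-p,\qquad \psi_M(\xi)=\frac{\Psi(e^{\xi/M})-p}{r_M}.
\]
The complex number $r_M$ fixes both the scale and the direction of the zoom. The maps $\psi_M$ are uniformly quasiconformal on disks that exhaust $\C$, and they fix $0$ and $1$. Hence they form a normal family. Each limit $\psi$ is a quasiconformal homeomorphism of $\C$ that is conformal on $\RH$. We call $\psi$ a \emph{tangent map} and put $\calD_\psi=\C\setminus\overline{\psi(\RH)}$.

The Laplace transform $\phi\mapsto\int_0^\infty\phi(x)e^{-x\xi}dx$ is an isometry of $L^2((0,\infty),dx/x)$ onto $A^2(\RH)$. Let $\calA$ be the image of the functions supported in $[0,1]$. Its reproducing kernel is $K^{(0)}$. For $b\in A^2(\RH)$ define
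\begin{equation}\label{T}
T_\psi b(\zeta)=\int_\RH\overline{b(\xi)}\,\frac{\psi'(\xi)}{(\psi(\xi)-\zeta)^2}\,dA(\xi),\qquad\zeta\in\calD_\psi .
\end{equation}
By Lemma \ref{lem:T}, $T_\psi\calA$ is a closed subspace of $A^2(\calD_\psi)$. Let $K_\psi$ be its reproducing kernel. It depends only on the restriction of $\psi$ to $\RH$.

\begin{thm}\label{thm:2}
Let $\Gamma$ be a quasicircle and $w=1$. Let $p\in\Gamma$ be any point with $\rho(p)<\infty$, and put $M=\rho(p)N$. Let $R_{N,k}$ be the $k$-point correlation function of the rescaled system $(\calX_N-p)/r_M$. Along any sequence $N\to\infty$ for which $\psi_M\to\psi$ locally uniformly in $\RH$,
\[
R_{N,k}(\zeta_1,\dots,\zeta_k)\to\det\big(K_\psi(\zeta_i,\zeta_j)\big)_{i,j=1}^k
\]
uniformly for $\zeta_1,\dots,\zeta_k$ in compact subsets of $\calD_\psi$.
\end{thm}

By normality, this describes all limit points. The hypothesis $\rho(p)<\infty$ is just the condition for the scale $r_M$ to be defined. By \eqref{Dini} below, it is equivalent to
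\begin{equation}\label{crit}
\sum_j2^j\,|r_{2^j}|^2<\infty .
\end{equation}

The domain $\calD_\psi$ is a half-plane exactly when $\psi(\xi)=\xi$ on $\RH$. In that case $T_\psi b(\zeta)=\overline{b(-\bar\zeta)}$, so that $K_\psi(\zeta,\eta)=K^{(0)}(-\zeta,-\eta)$. In all other cases the limit process is supported on a set that is not a half-plane.

\begin{eg*}[Flat tangents]
Suppose that $\Gamma$ is asymptotically conformal, that is, $(|u|-1)\Psi''(u)/\Psi'(u)\to0$ as $|u|\downarrow1$. This class of quasicircles contains all $C^1$ curves and some nonrectifiable ones \cite[Section 11.2]{Po}. Every tangent map is the identity on $\RH$. In particular $|r_{2M}/r_M|\to1/2$, so \eqref{crit} holds. Thus the limit is $K^{(0)}$ at every point of the wall, along the full sequence. For an analytic wall $r_M\sim\Psi'(1)/M$, and we obtain the hard edge correlation functions of \cite{CW}.
\end{eg*}

\begin{eg*}[A Julia set]
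Let $\Gamma$ be the Julia set of $z^2+c$ for small $c\ne0$, and let $\Omega$ be the basin of infinity. Then $\Gamma$ is a quasicircle and $\Psi(u^2)=\Psi(u)^2+c$; see \cite{CG}. The point $p=\Psi(1)$ is a fixed point with multiplier $\lambda=1+\sqrt{1-4c}$. Composing $\Psi(e^s)$ with the Koenigs coordinate at $p$ gives a conformal map $\Upsilon$ with $\Upsilon(2s)=\lambda\Upsilon(s)$, and this relation extends $\Upsilon$ to $\RH$.

Hence $|r_M|\asymp M^{-\log_2|\lambda|}$, and \eqref{crit} holds because $|\lambda|^2>2$. If $\rho(p)N_k/2^k\to\tau\in(0,\infty)$, the tangent map along $N_k$ is $\Upsilon(\xi/\tau)/\Upsilon(1/\tau)$. It is not the identity, since $\lambda\ne2$. The limit process is therefore different from \eqref{Kalpha}, and for given $\tau$ it is the same for all potentials.
\end{eg*}

\subsection{Comments and related works}

\subsubsection{Hard walls and Bergman polynomials}
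Finer asymptotics at circular walls were obtained by Ameur, Charlier and Cronvall \cite{ACC}. For smooth domains and $w=1$, the boundary behavior of $\bfL_M$ goes back to Lubinsky \cite{Lu2} and Totik \cite{To}. Johansson and Viklund \cite{JV} studied the partition function of the wall gas through the Grunsky operator. We know of no earlier universality theorem for a Coulomb gas at a fractal hard wall.

\subsubsection{Sources of the method}
Lemma \ref{lem:ineq} is a version of Lubinsky's comparison inequality \cite{Lu1}. Combining a pointwise bound with a count of the total mass follows Berman \cite{Be}. Section \ref{sec:lim} follows the plan of \cite{CW}: test functions give the lower bound, and a restriction on the spectrum of limit functions gives the upper bound. The operator \eqref{T} is the Schiffer, or Faber, operator. Its invertibility for quasicircles is due to Napalkov and Yulmukhametov \cite{NY}; see also \cite{SS}.

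\subsubsection{Limitations}
Theorem \ref{thm:1} describes typical particles, and makes no claim about a prescribed point of the wall. The pointwise Theorem \ref{thm:2} is proved only for quasicircles and $w=1$. Both theorems use the determinantal structure, and both require the wall to lie inside the droplet, as in \cite{Seo,CW}.

\section{Comparison with the wall gas}\label{sec:comp}

In this section, norms of functions are taken in $L^2(\mu)$.

\subsection{Macroscopic estimates}

\begin{lem}\label{lem:macro}
As $N,M\to\infty$, the following hold.
\begin{enumerate}
\item[(i)] Uniformly for polynomials $P$ of degree less than $N$ and for $f\in\calP_M$,
\[
|P|^2\le e^{NV+o(N)}\|Pe^{-NQ/2+h/2}\|^2,\qquad |f|^2\le|m'|^2e^{2Mg+o(M)}\|f\|^2\qquad\text{on }\C .
\]
\item[(ii)] $N^{-1}\bfR_N\,d\mu\to\sigma$ and $M^{-1}\bfL_M\,d\mu\to\omega$ weakly.
\item[(iii)] If $U$ is a disk with $(\sigma+\omega)(\partial U)=0$, then $\|\1_U\Pi_N\1_{U^c}\|_1=o(N)$ and $\|\1_U\Lambda_M\1_{U^c}\|_1=o(M)$.
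\end{enumerate}
\end{lem}

\begin{proof}
We give the arguments for $\calW_N$. Those for $\calP_M$ are the same, with $Q=h=0$ and in the coordinate $m$. Take $R$ large, and let $E$ be the closure of the connected open set $\calD\cap D(0,R)$.

(i) Suppose that $\int_E|P_N|^2e^{-NQ+h}d\mu\le1$ and $\deg P_N\le N$, and put $u_N=N^{-1}\log|P_N|^2$. The sub-mean value inequality gives $u_N\le Q+o(1)$ locally uniformly in $\calD\cap D(0,R)$. In view of the degree bound, the $u_N$ are locally bounded above in $\C$. Any subharmonic $L^1_{\rm loc}$ limit of them is at most $Q$ on $\calD\cap D(0,R)$. It is then at most $Q$ on $E$, because a connected open set is not thin at any point of its closure \cite[Theorem 3.8.3]{Ra}. Hartogs' lemma gives $\sup_E(u_N-Q)\le o(1)$. The weighted Bernstein--Walsh inequality \cite[Theorem III.2.1]{ST} now gives $u_N\le V+o(1)$ on $\C$.

(ii) We have just proved the Bernstein--Markov property of $\mu|_E$ for the continuous weight $Q$: weighted sup norms on $E$ are bounded by $e^{o(N)}$ times weighted $L^2$ norms. This property implies that the normalized one-point measures of the gas on $E$ converge weakly to the equilibrium measure of $Q$ on $E$; see \cite{BL} or \cite[Theorem B]{BBW}. That measure is $\sigma$.

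This settles the case of bounded $\calD$. Otherwise, $\bfR_N$ is dominated on $E$ by the one-point function of the gas on $E$, and its mass outside $E$ tends to zero by (i). Both functions have mass $N$, so the limits agree.

(iii) Multiplication by $m$ maps a subspace of codimension one of $\calW_N$ into $\calW_N$. So $(I-\Pi_N)m\Pi_N$ has rank at most one, and
\[
\iint|m(z)-m(\zeta)|^2|\bfK_N(z,\zeta)|^2d\mu(z)\,d\mu(\zeta)=2\|(I-\Pi_N)m\Pi_N\|_2^2\le2\sup_\calD|m|^2 .
\]
Thus the pairs $(z,\zeta)\in U\times U^c$ with $\dist(z,\partial U)\ge\delta$ contribute $O_\delta(1)$ to $\|\1_U\Pi_N\1_{U^c}\|_2^2$. By (ii), the other pairs contribute at most $N\sigma\{\dist(\cdot,\partial U)\le\delta\}+o(N)$. Hence $\|\1_U\Pi_N\1_{U^c}\|_2^2=o(N)$. The rank is at most $N$, so the trace norm is $o(N)$.
\end{proof}

\subsection{Transplanting polynomials}
For $z$ near $\Gamma$ put
\[
H_z(\zeta)=Q(z)+2\partial Q(z)(\zeta-z)+\partial^2Q(z)(\zeta-z)^2,
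\]
and let $c_0=\frac12\min_\Gamma\Delta Q$. Fix $p\in\Gamma$ and $0<t<\rho(p)$. By \eqref{Green}, as $\zeta\to p$ in $\Omega$ the quotient $G(\zeta,a)/g(\zeta)$ tends to the integrand in \eqref{rho}. Fatou's lemma and \eqref{sigmaV} give
\[
\liminf_{\Omega\ni\zeta\to p}\frac{V(\zeta)-Q(\zeta)}{2g(\zeta)}\ge\rho(p).
\]
Together with Taylor's formula, this yields a radius $r=r(p,t)$ such that $o\notin \overline{D(p,4r)}$ and
\begin{equation}\label{local}
V(\zeta)\ge Q(\zeta)+2tg(\zeta),\qquad Q(\zeta)-\re H_z(\zeta)\ge c_0|\zeta-z|^2,\qquad z,\zeta\in D(p,4r).
\end{equation}
Choose $\chi\in C_c^\infty(D(p,3r))$ with $0\le\chi\le1$ and $\chi=1$ on $D(p,2r)$. For $z\in D(p,r)$ define
\[
\Theta_z(\zeta)=\chi(\zeta)\exp\Big(\frac N2\big(H_z(\zeta)-Q(\zeta)\big)+\frac{h(\zeta)-h(z)}2\Big).
\]
Then $\Theta_z(z)=1$. By \eqref{local} and the continuity of $h$, uniformly in $z$ and $\zeta$,
\begin{equation}\label{Theta}
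|\Theta_z(\zeta)|^2\le(1+o(1))\,e^{-c_0N|\zeta-z|^2/2}.
\end{equation}

\begin{lem}\label{lem:transplant}
Let $M=\lfloor tN\rfloor$. There is $c>0$ such that for all large $N$, all $z\in\calD\cap D(p,r)$ and all $f\in\calP_M$, some $W\in\calW_N$ satisfies
\[
\|W-f\Theta_z\|+|W(z)-f(z)|\le e^{-cN}\|f\| .
\]
\end{lem}

\begin{proof}
Assume $\|f\|=1$ and put $F=\chi fe^{NH_z/2}$. On the support of $\dbar\chi$ we have $|\zeta-z|\ge r$. So Lemma \ref{lem:macro}(i) and \eqref{local} give
\[
|\dbar F|^2\le e^{N(V-c_0r^2)+o(N)} .
\]
H\"ormander's theorem \cite[Theorem 4.4.2]{Ho}, with the subharmonic weight $(N-1)V$, provides a solution of $\dbar u=\dbar F$ with
\[
\int\frac{|u|^2e^{-(N-1)V}}{(1+|\zeta|^2)^2}\,dA\le\int|\dbar F|^2e^{-(N-1)V}dA\le e^{-c_0r^2N+o(N)} .
\]
The function $P=F-u$ is entire, and $\int|P|^2(1+|\zeta|^2)^{-N-1}dA<\infty$. Hence $P$ is a polynomial of degree less than $N$.

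For $0<\delta<1$, the Cauchy--Green formula gives
\[
|u(\zeta)|^2\le C_\delta\Big(\int_{D(\zeta,\delta)}|u|^2dA+\sup_{D(\zeta,\delta)}|\dbar u|^2\Big).
\]
For large $|\zeta|$, the growth assumption gives $\sup_{D(\zeta,1)}V\le Q(\zeta)-c\log(1+|\zeta|^2)$. On the remaining compact part of $\overline\calD$ we have $\sup_{D(\zeta,\delta)}V\le Q(\zeta)+c_0r^2/2$ if $\delta$ is small. Therefore, for some $c>0$ and all large $N$,
\[
|u(\zeta)|^2e^{-NQ(\zeta)}\le e^{-3cN}(1+|\zeta|^2)^{-2},\qquad\zeta\in\overline\calD .
\]
The right side is $\mu$-integrable, so $W=Pe^{-NQ/2+(h-h(z))/2}$ has the required properties.
\end{proof}

\begin{lem}\label{lem:ineq}
Let $M=\lfloor tN\rfloor$ and
\[
J(z)=\int|\bfL_M(\zeta,z)|^2\big(1-e^{-c_0N|\zeta-z|^2/2}\big)\,d\mu(\zeta).
\]
Then, uniformly for $z\in\calD\cap D(p,r)$,
\[
\|\bfK_N(\cdot,z)-\bfL_M(\cdot,z)\Theta_z\|^2+J(z)\le\bfR_N(z)-\bfL_M(z)+o(1)\big(\bfR_N(z)+\bfL_M(z)\big).
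\]
In particular, $\bfR_N(z)\ge(1-o(1))\bfL_M(z)$.
\end{lem}

\begin{proof}
Write $R=\bfR_N(z)$ and $L=\bfL_M(z)$. Note that $L\ge|m'(z)|^2/\|m'\|^2$ is bounded below. Apply Lemma \ref{lem:transplant} to $f=\bfL_M(\cdot,z)$, for which $f(z)=\|f\|^2=L$. The reproducing property gives
\[
\langle f\Theta_z,\bfK_N(\cdot,z)\rangle=W(z)+O(e^{-cN}\sqrt{LR})=L+o(1)(R+L).
\]
Hence
\[
\|\bfK_N(\cdot,z)-f\Theta_z\|^2=R-2L+\|f\Theta_z\|^2+o(1)(R+L).
\]
Finally, $\|f\Theta_z\|^2\le(1+o(1))(L-J(z))$ by \eqref{Theta}.
\end{proof}

The term $J$ replaces geometric information about the wall. Where the two densities nearly agree, it shows that the correlations of the wall gas live on a scale much smaller than $N^{-1/2}$. On that scale $\Theta_z$ is close to a cocycle.

\subsection{Coupling}
We use the domination theorem of Goldman and Lyons \cite[Theorem 3]{Go}, \cite[Section 3]{Ly}. If $0\le K\le K'\le I$ are trace class operators on $L^2(\mu)$, then their determinantal processes can be coupled so that the first is contained in the second. The expected size of the difference is $\tr(K'-K)$.

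\begin{lem}\label{lem:couple}
Let $0\le K,K'\le I$ be of trace class, and let $n\ge1$. Their processes can be coupled so that the expected size of the symmetric difference is at most $\|K-K'\|_1+(\tr K+\tr K')/n$.
\end{lem}

\begin{proof}
For $0\le j\le n$ put
\[
K_j=\Big(1-\frac1n\Big)\Big(K+\frac jn(K'-K)\Big),\qquad A_j=K_j+\frac1n\Big(1-\frac1n\Big)(K'-K)_+ .
\]
For $j<n$ we have $K_j,K_{j+1}\le A_j\le I$. Passing from $K_j$ to $K_{j+1}$ through $A_j$ therefore costs at most $\|K-K'\|_1/n$. Passing from $K$ to $K_0$ and from $K_n$ to $K'$ costs $(\tr K+\tr K')/n$. It remains to compose these couplings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Fix $0<\epsilon<1$. The constants $C$ below depend only on $Q$ and $\Gamma$.

\emph{Step 1: covering the wall.}
For $\omega$-almost every $p$, the quotient $\sigma(D(p,s))/\omega(D(p,s))$ tends to $\rho(p)<\infty$ as $s\to0$. For such $p$ choose $t_p>0$ with $t_p<\rho(p)<t_p+\epsilon$. The Vitali covering theorem for Radon measures \cite[Theorem 2.8]{Mat} gives disjoint disks $U_1,\dots,U_n$, with centers $p_k$ and $t_k=t_{p_k}$, such that $U_k\subset D(p_k,r(p_k,t_k))$, $(\sigma+\omega)(\partial U_k)=0$, and
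\begin{equation}\label{cover}
t_k\,\omega(U_k)\le\sigma(U_k)\le(t_k+\epsilon)\,\omega(U_k),\qquad\omega(U_0)\le\epsilon .
\end{equation}
Here $1\le k\le n$ and $U_0=\C\setminus\bigcup_{k\ge1}U_k$. Put $M_k=\lfloor t_kN\rfloor$. For $z\in U_k$ we define $\Theta_z$ and $J(z)$ using $p_k$ and $t_k$. Integrating Lemma \ref{lem:ineq} and using Lemma \ref{lem:macro}(ii), we obtain
\begin{equation}\label{integrated}
\sum_{k\ge1}\int_{U_k}\Big(\|\bfK_N(\cdot,z)-\bfL_{M_k}(\cdot,z)\Theta_z\|^2+J(z)\Big)d\mu(z)\le\epsilon N+o(N).
\end{equation}
By \eqref{cover}, we also have $\sum_{k\ge1}\int_{U_k}\bfL_{M_k}d\mu\le N+o(N)$.

\emph{Step 2: the cocycle.}
Let $\delta=\epsilon^{1/5}$, and take a uniformly random translate of the square grid of mesh $\delta N^{-1/2}$. On a square whose center $q$ lies in a fixed small neighborhood of $\Gamma$, put
\[
\theta(\zeta)=N\im\big(\partial Q(q)(\zeta-q)\big).
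\]
On the other squares put $\theta=0$. We may assume that the disks $U_k$, $k\ge1$, lie well inside this neighborhood.

Let $z\in U_k$ with $k\ge1$. If $\zeta$ lies in the same square as $z$, Taylor's formula gives
\[
|\Theta_z(\zeta)-e^{i\theta(\zeta)-i\theta(z)}|\le C\delta^2+o(1).
\]
If $|\zeta-z|\le\delta^2N^{-1/2}$, the two points lie in different squares with probability at most $2\delta$. Otherwise $1-e^{-c_0N|\zeta-z|^2/2}\ge\delta^4/C$. So for all $\zeta$,
\[
\E\,|\Theta_z(\zeta)-e^{i\theta(\zeta)-i\theta(z)}|^2\le C\delta+C\delta^{-4}\big(1-e^{-c_0N|\zeta-z|^2/2}\big)+o(1).
\]
Multiply by $|\bfL_{M_k}(\zeta,z)|^2$, integrate, and use \eqref{integrated}. For some translate of the grid we get
\begin{equation}\label{HS}
\sum_{k\ge1}\big\|(\Pi_N-\Lambda_{M_k}^\theta)\1_{U_k}\big\|_2^2\le C(\delta+\delta^{-4}\epsilon)N+o(N)\le C\epsilon^{1/5}N+o(N).
\end{equation}

\emph{Step 3: the trace norm.}
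We apply the inequality $\|A^*A-B^*B\|_1\le\|A-B\|_2(\|A\|_2+\|B\|_2)$ to $A=\Pi_N\1_{U_k}$ and $B=\Lambda^\theta_{M_k}\1_{U_k}$. By \eqref{HS} and the Cauchy--Schwarz inequality,
\[
\sum_{k\ge1}\big\|\1_{U_k}(\Pi_N-\Lambda^\theta_{M_k})\1_{U_k}\big\|_1\le C\epsilon^{1/10}N+o(N).
\]
The spaces $\calP_M$ are nested, so $\Lambda^\theta_{M_k}-\Lambda^\theta_M$ is positive or negative. Thus
\[
\lim\frac1N\big\|\1_{U_k}(\Lambda^\theta_{M_k}-\Lambda^\theta_M)\1_{U_k}\big\|_1=|t_k-t|\,\omega(U_k)\le|\sigma-t\omega|(U_k)+\epsilon\,\omega(U_k).
\]
On the remaining set,
\[
\limsup\frac1N\big\|\1_{U_0}(\Pi_N-\Lambda^\theta_M)\1_{U_0}\big\|_1\le(\sigma+t\omega)(U_0)\le|\sigma-t\omega|(U_0)+2t\epsilon .
\]
The off-diagonal blocks have trace norm $o(N)$ by Lemma \ref{lem:macro}(iii). Adding up,
\[
\limsup\frac1N\|\Pi_N-\Lambda_M^\theta\|_1\le\|\sigma-t\omega\|+C\epsilon^{1/10}+(2t+1)\epsilon .
\]
A diagonal choice with $\epsilon\to0$ gives the upper bound in (a).

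Conversely, let $\theta$ be arbitrary and let $\varphi$ be continuous with $|\varphi|\le1$. Then the trace norm is at least
\[
\big|\tr\varphi(\Pi_N-\Lambda_M^\theta)\big|=N\Big|\int\varphi\,d(\sigma-t\omega)\Big|+o(N).
\]
This proves (a) and its optimality.

\emph{Step 4: the coupling.}
For any coupling, let $N\nu_N$ be the mean measure of $\calX_N\triangle\calY_M$. Then $N\nu_N\ge|\bfR_N-\bfL_M|\,\mu$. By Lemma \ref{lem:macro}(ii), every vague limit of $\nu_N$ dominates $|\sigma-t\omega|$, which gives the optimality in (b). By (a) and Lemma \ref{lem:couple} with $n=N$, there are couplings with $\limsup\|\nu_N\|\le\|\sigma-t\omega\|$. For these, $\nu_N\to|\sigma-t\omega|$ weakly.
\end{proof}

\section{Hard edge scaling limits}\label{sec:lim}

We now prove Theorem \ref{thm:2}. Write $\rho=\rho(p)$ and $M=\rho N$. Passing to subsequences, we may assume that $\psi_M\to\psi$ locally uniformly in $\C$. The inverse maps then converge as well.

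We use standard properties of quasiconformal maps \cite[Chapter 3]{AIM}. They preserve sets of zero area, distort Dirichlet integrals by a bounded factor, and are locally quasisymmetric. Put
\[
\Xi(s)=\Psi(e^s),\qquad d(\delta)=\max_{|s|\le\delta}|\Xi(s)-p| .
\]
For small $\delta$, quasisymmetry gives
\begin{equation}\label{qs}
d(2\delta)\asymp d(\delta)\asymp|\Xi(\delta)-p|,\qquad\operatorname{area}\Xi\big(D(\delta,\delta/4)\big)\asymp d(\delta)^2 .
\end{equation}
At $a=\Xi(s)$ the integrand in \eqref{rho} is at most $C/|s|$, and it is at least $c/\delta$ for $s\in D(\delta,\delta/4)$. Since $\sigma_0$ is comparable to area near $\Gamma$, a dyadic decomposition shows that
\begin{equation}\label{Dini}
\rho(p)<\infty\iff\sum_{j\text{ large}}2^jd(2^{-j})^2<\infty .
\end{equation}
In particular, $N|r_M|^2\to0$.

\subsection{The limit space}
Let $\calS F(\zeta)=-\,\mathrm{p.v.}\!\int F(u)(u-\zeta)^{-2}dA(u)$ be the Beurling transform. It is an isometry of $L^2(\C)$ and is symmetric for the bilinear pairing. It satisfies $\calS\dbar k=\partial k$ whenever $\nabla k\in L^2(\C)$; see \cite[Chapter 4]{AIM}.

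For $b\in A^2(\RH)$, put $b^\psi=(b\circ\psi^{-1})(\psi^{-1})'$ on $\psi(\RH)$ and $b^\psi=0$ elsewhere. Then $\|b^\psi\|=\|b\|$, and a change of variables gives
\begin{equation}\label{TS}
T_\psi b=-\calS\,\overline{b^\psi}\quad\text{on }\calD_\psi .
\end{equation}
We include the short proof of the next lemma, since the identity \eqref{pairing} is needed later.

\begin{lem}\label{lem:T}
The map $T_\psi$ is a conjugate-linear isomorphism of $A^2(\RH)$ onto $A^2(\calD_\psi)$. If $\nabla k\in L^2(\C)$ and $k$ is holomorphic in $\RH$, then
\begin{equation}\label{pairing}
\int_{\calD_\psi}T_\psi b\cdot\dbar(k\circ\psi^{-1})\,dA=-\int_\RH\bar b\,k'\,dA .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{TS}, $\|T_\psi b\|\le\|b\|$. The function $\dbar(k\circ\psi^{-1})$ vanishes almost everywhere outside $\calD_\psi$. So the left side of \eqref{pairing} equals $-\int\overline{b^\psi}\,\partial(k\circ\psi^{-1})\,dA$, which is the right side.

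Take for $k$ a primitive of $b$, extended to $\C$ by $k(-\bar\xi)=k(\xi)$. Then \eqref{pairing} gives $\|b\|^2\le C\|T_\psi b\|\,\|b\|$. Hence $T_\psi$ is injective with closed range.

Suppose that $F\in A^2(\calD_\psi)$ is orthogonal to the range. The restriction of $\calS(\bar F\1_{\calD_\psi})$ to $\psi(\RH)$ lies in $A^2(\psi(\RH))$ and is orthogonal to every $b^\psi$, so it vanishes. Differentiating at a point $a\in\psi(\RH)$, we see that $F$ is orthogonal to $(\zeta-a)^{-n}$ for all $n\ge2$. The change of variable $1/(\zeta-a)$ turns these functions into the monomials on a bounded Jordan domain. Polynomials are dense in the Bergman space of such a domain \cite[Chapter I, \S3]{Ga}. Thus $F=0$.
\end{proof}

\subsection{The lower bound}

\begin{lem}\label{lem:lower}
For $\zeta\in\calD_\psi$ we have $\liminf|r_M|^2\,\bfR_N(p+r_M\zeta)\ge K_\psi(\zeta,\zeta)$.
\end{lem}

\begin{proof}
Let $0<\tau<1$ and $0\ne\phi\in C_c^\infty(0,\tau)$, and let $b$ be the Laplace transform of $\phi$. For $z\in\calD$ put
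\[
f_M(z)=\int_{|u|>1}\overline{b_M(u)}\,\frac{\Psi'(u)}{(\Psi(u)-z)^2}\,dA(u),\qquad b_M(u)=\sum_{n\ge1}\phi(n/M)\,u^{-n-1}.
\]
Expanding at $u=\infty$ gives $\Psi'(u)(\Psi(u)-z)^{-2}=\sum_{n\ge1}q_n(z)u^{-n-1}$ with $q_n\in\calP_n$. The powers of $u$ are orthogonal, so $f_M\in\calP_{\lfloor\tau M\rfloor}$.

Let $a_M(\zeta)=r_M\big((b_M\circ\Phi)\Phi'\big)(p+r_M\zeta)$ when $p+r_M\zeta\in\Omega$, and let $a_M(\zeta)=0$ otherwise. At $\zeta=\psi_M(\xi)$ with $\xi\in\RH$,
\[
a_M(\zeta)\,\psi_M'(\xi)=\frac1M\sum_n\phi(n/M)e^{-n\xi/M},
\]
and the right side tends to $b(\xi)$ locally uniformly. Hence $a_M\to b^\psi$ almost everywhere. Moreover, $\|a_M\|^2=\sum_n|\phi(n/M)|^2/n\to\|b\|^2$. So $a_M\to b^\psi$ in $L^2(\C)$.

On the rescaled domain $(\calD-p)/r_M$ we have $r_Mf_M(p+r_M\zeta)=-\calS\overline{a_M}(\zeta)$. The indicators of these domains converge almost everywhere to $\1_{\calD_\psi}$. By \eqref{TS},
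\[
\|f_M\|_{A^2(\calD)}\to\|T_\psi b\|,\qquad r_Mf_M(p+r_M\zeta)\to T_\psi b(\zeta).
\]
Lemma \ref{lem:ineq} with $t=\tau\rho$ and the extremal property of $\bfL_{\lfloor\tau M\rfloor}$ now give
\[
\liminf|r_M|^2\,\bfR_N(p+r_M\zeta)\ge\frac{|T_\psi b(\zeta)|^2}{\|T_\psi b\|^2}.
\]
As $\tau$ and $\phi$ vary, the functions $b$ are dense in $\calA$. So the supremum of the right side is $K_\psi(\zeta,\zeta)$.
\end{proof}

\subsection{Discarding the high frequencies}
We first bound $V$ from above near $p$.

\begin{lem}\label{lem:V}
For each $\epsilon>0$ there is $C_1>0$ such that, for all small $s$,
\begin{align}
(Q-\re H_p)(\Xi(s))&\le C_1d(|s|)^2,\label{Qup}\\
(V-\re H_p)(\Xi(s))&\le2(1+\epsilon)\rho\re s+C_1d(|s|)^2\qquad\text{if }\re s>0.\label{Vup}
\end{align}
\end{lem}

\begin{proof}
The first bound is Taylor's formula. For the second, put $z=\Xi(s)$ and recall that $V(z)-Q(z)=\int_\Omega2G(z,a)\,d\sigma_0(a)$.

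Choose $B=B(\epsilon)$ large. Suppose that $|\Phi(a)-1|\ge B|s|$. Then \eqref{Green} and $\log(1+x)\le x$ show that $2G(z,a)$ is at most $2(1+\epsilon)\re s$ times the integrand in \eqref{rho}. These points contribute at most $2(1+\epsilon)\rho\re s$.

By \eqref{qs}, the other points $a$ lie in $D(p,Cd(|s|))$. Koebe's one-quarter and growth theorems give
\[
G(z,a)\le\log\big(2+C\dist(a,\Gamma)/|z-a|\big)
\]
for $z,a$ near $\Gamma$. If $\infty\in\Omega$, we apply them after an inversion about a point of $\calD$. Since $\sigma_0$ has bounded density near $\Gamma$, these points contribute at most $Cd(|s|)^2$. Adding \eqref{Qup} and enlarging $C_1$ proves \eqref{Vup}.
\end{proof}

To $W=Pe^{-NQ/2+h/2}\in\calW_N$ we associate the entire functions
\[
f=Pe^{-NH_p/2+h(p)/2},\qquad F(\zeta)=r_Mf(p+r_M\zeta).
\]
Since $N|r_M|^2\to0$, we have, uniformly on compact sets and in $W$,
\begin{equation}\label{FW}
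|F(\zeta)|=(1+o(1))\,|r_MW(p+r_M\zeta)| .
\end{equation}
So if $\|W_N\|\le1$, the corresponding functions $F_N$ form a normal family in $\calD_\psi$. By Fatou's lemma, every limit has norm at most $1$ in $A^2(\calD_\psi)$.

\begin{lem}\label{lem:upper}
Every such limit $F$ belongs to $T_\psi\calA$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:T}, $F=T_\psi b$ for some $b\in A^2(\RH)$. Let $\epsilon>0$, and let $\kappa$ be the Laplace transform of a function in $C_c^\infty(1+2\epsilon,\infty)$. As $\epsilon$ and $\kappa$ vary, the derivatives $\kappa'$ are dense in $\calA^\perp$. Let $k$ be the extension of $\kappa|_{\overline\RH}$ to $\C$ with $k(-\bar\xi)=k(\xi)$. By \eqref{pairing}, it suffices to prove that
\begin{equation}\label{goal}
\int_{\calD_\psi}F\,\dbar(k\circ\psi^{-1})\,dA=0 .
\end{equation}
We shall damp $k$ so that it can be cut off at a macroscopic distance from $p$, where Lemma \ref{lem:macro}(i) is accurate enough.

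Take $C_1$ from Lemma \ref{lem:V}. By \eqref{Dini}, we can choose $j_0$ so large that
\[
\epsilon':=\frac{9C_1}{\rho}\sum_{j\ge j_0}2^jd(2^{-j})^2\le\epsilon
\]
and that Lemma \ref{lem:V} applies for $|s|\le\delta:=2^{-j_0}$. For $\re s\ge0$ put
\[
A(s)=9C_1\sum_{j\ge j_0}d(2^{-j})^2\,\frac{s}{s+2^{-j}} .
\]
The real part of the $j$-th fraction is at least $|s|^2/(|s|+2^{-j})^2$, which is at least $1/9$ when $2^{-j-1}<|s|\le2^{-j}$. Hence
\[
\re A(s)\ge C_1d(|s|)^2\quad\text{for }|s|\le\delta,\qquad|A'(s)|\le\rho\epsilon' .
\]
By dominated convergence, $NA(\xi/M)\to\epsilon'\xi$ locally uniformly in $\overline\RH$.

Let $\chi_0$ be smooth, with $\chi_0=1$ on $[0,\frac12]$ and $\chi_0=0$ on $[1,\infty)$. Define
\[
k_N(\xi)=\kappa(\xi)\,e^{\epsilon'\xi-NA(\xi/M)}\,\chi_0\Big(\frac{|\xi|}{\delta M}\Big),\qquad\re\xi\ge0,
\]
and extend by $k_N(-\bar\xi)=k_N(\xi)$. Then $k_N$ is Lipschitz with compact support, and $k_N\to k$ locally uniformly. Integration by parts gives $|\kappa|+|\kappa'|\le C(1+|\xi|)^{-2}e^{-(1+2\epsilon)\re\xi}$ on $\RH$. Therefore
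\begin{equation}\label{gradk}
|\nabla k_N(\xi)|\le C(1+|\xi|)^{-2}\exp\big(-(1+\epsilon)|\re\xi|-NC_1d(|\xi|/M)^2\big),\qquad|\xi|\le\delta M .
\end{equation}
Since $F_N$ is entire,
\begin{equation}\label{Stokes}
\int_\C F_N\,\dbar(k_N\circ\psi_M^{-1})\,dA=0 .
\end{equation}
We split this integral according to the sign of $\re\xi$, where $\xi=\psi_M^{-1}(\zeta)$.

For $\re\xi>0$, the integrand vanishes unless $\delta/2\le|\xi|/M\le\delta$. There Lemma \ref{lem:macro}(i) and \eqref{Vup} give
\[
|f_N(\Xi(\xi/M))|\le\exp\big((1+\epsilon)\re\xi+\tfrac12NC_1d(|\xi|/M)^2+o(N)\big).
\]
The change of variables to $\xi$ produces the factor $|r_M\psi_M'(\xi)|$. Its integral over this region is $O(M)$, by the Cauchy--Schwarz inequality and the area formula. By \eqref{gradk}, this part of \eqref{Stokes} is at most $\exp(-\frac12NC_1d(\delta/2)^2+o(N))$, and so tends to zero.

For $\re\xi<0$, \eqref{Qup} shows that $F_Ne^{-NC_1d(|\xi|/M)^2/2}$ is bounded in $L^2(dA(\zeta))$ on the region of integration. Let $E\subset-\RH$ be compact. By \eqref{gradk} and the bounded distortion of Dirichlet integrals, the points with $\xi\in(-\RH)\setminus E$ contribute at most
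\[
C\Big(\int_{(-\RH)\setminus E}(1+|\xi|)^{-4}dA\Big)^{1/2}.
\]
This is arbitrarily small for large $E$, uniformly in $N$.

On compact subsets of $\calD_\psi$, the functions $F_N$ converge uniformly to $F$. The functions $k_N\circ\psi_M^{-1}$ converge locally uniformly to $k\circ\psi^{-1}$ and have bounded Dirichlet integrals, so their gradients converge weakly in $L^2$. Passing to the limit in \eqref{Stokes} gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Take an orthonormal basis of $\calW_N$, let $F^{(1)},\dots,F^{(N)}$ be the associated entire functions, and put
\[
K_N(\zeta,\eta)=\sum_{j=1}^NF^{(j)}(\zeta)\overline{F^{(j)}(\eta)} .
\]
Then $K_N(\zeta,\zeta)$ is the maximum of $|F(\zeta)|^2$ over $\|W\|\le1$. Applying Lemma \ref{lem:upper} to maximizers gives $\limsup K_N(\zeta,\zeta)\le K_\psi(\zeta,\zeta)$. Lemma \ref{lem:lower} and \eqref{FW} give the opposite inequality for the lower limit.

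The kernels $K_N$ are locally bounded on $\calD_\psi^2$ and holomorphic in $(\zeta,\bar\eta)$. Such a function is determined by its values on the diagonal. So $K_N\to K_\psi$ locally uniformly, by Montel's theorem.

Finally, up to a factor $1+o(1)$, the rescaled kernel $|r_M|^2\bfK_N(p+r_M\zeta,p+r_M\eta)$ equals
\[
c_N(\zeta)\overline{c_N(\eta)}\,K_N(\zeta,\eta),\qquad c_N(\zeta)=e^{iN\im H_p(p+r_M\zeta)/2}.
\]
The unimodular factors cancel in the determinants that define $R_{N,k}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACC} Y. Ameur, C. Charlier and J. Cronvall, \emph{Random normal matrices: eigenvalue correlations near a hard wall}, arXiv:2306.14166.

\bibitem{AHM} Y. Ameur, H. Hedenmalm and N. Makarov, \emph{Fluctuations of eigenvalues of random normal matrices}, Duke Math. J. \textbf{159} (2011), 31--81.

\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.

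\bibitem{Be} R. Berman, \emph{Bergman kernels and equilibrium measures for polarized pseudoconcave domains}, arXiv:math/0608226.

\bibitem{BBW} R. Berman, S. Boucksom and D. Witt Nystr\"om, \emph{Fekete points and convergence towards equilibrium measures on complex manifolds}, Acta Math. \textbf{207} (2011), 1--27.

\bibitem{BL} T. Bloom and N. Levenberg, \emph{Strong asymptotics for Christoffel functions of planar measures}, J. Anal. Math. \textbf{106} (2008), 353--371.

\bibitem{CG} L. Carleson and T. W. Gamelin, \emph{Complex Dynamics}, Springer, 1993.

\bibitem{Ch} C. Charlier, \emph{Hole probabilities and balayage of measures for planar Coulomb gases}, arXiv:2311.15285.

\bibitem{CW} J. Cronvall and A. Wennman, \emph{A direct approach to soft and hard edge universality for random normal matrices}, arXiv:2511.18628.

\bibitem{Ga} D. Gaier, \emph{Lectures on Complex Approximation}, Birkh\"auser, 1987.

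\bibitem{Go} A. Goldman, \emph{The Palm measure and the Voronoi tessellation for the Ginibre process}, Ann. Appl. Probab. \textbf{20} (2010), 90--128.

\bibitem{HW} H. Hedenmalm and A. Wennman, \emph{Planar orthogonal polynomials and boundary universality in the random normal matrix model}, Acta Math. \textbf{227} (2021), 309--406.

\bibitem{Ho} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.

\bibitem{JV} K. Johansson and F. Viklund, \emph{Coulomb gas and the Grunsky operator on a Jordan domain with corners}, arXiv:2309.00308.

\bibitem{Lu1} D. S. Lubinsky, \emph{A new approach to universality limits involving orthogonal polynomials}, Ann. of Math. \textbf{170} (2009), 915--939.

\bibitem{Lu2} D. S. Lubinsky, \emph{Universality type limits for Bergman orthogonal polynomials}, Comput. Methods Funct. Theory \textbf{10} (2010), 135--154.

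\bibitem{Ly} R. Lyons, \emph{Determinantal probability: basic properties and conjectures}, Proceedings of the ICM, Seoul 2014, Vol. IV, 137--161.

\bibitem{Ma} N. G. Makarov, \emph{On the distortion of boundary sets under conformal mappings}, Proc. London Math. Soc. \textbf{51} (1985), 369--384.

\bibitem{Mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{NY} V. V. Napalkov, Jr. and R. S. Yulmukhametov, \emph{On the Hilbert transform in Bergman space}, Math. Notes \textbf{70} (2001), 61--70.

\bibitem{Po} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.

\bibitem{Ra} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\bibitem{ST} E. B. Saff and V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.

\bibitem{SS} E. Schippers and W. Staubach, \emph{Analysis on quasidisks: a unified approach through transmission and jump problems}, EMS Surv. Math. Sci. \textbf{9} (2022), 31--97.

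\bibitem{Seo} S.-M. Seo, \emph{Edge behavior of two-dimensional Coulomb gases near a hard wall}, arXiv:2010.08818.

\bibitem{To} V. Totik, \emph{Christoffel functions on curves and domains}, Trans. Amer. Math. Soc. \textbf{362} (2010), 2053--2087.

\bibitem{ZS} K. \.Zyczkowski and H.-J. Sommers, \emph{Truncations of random unitary matrices}, J. Phys. A \textbf{33} (2000), 2045--2057.

\end{thebibliography}

\end{document}
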